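\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\setlist[enumerate]{label=(\roman*),leftmargin=0.9cm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Fut}{Fut}
\DeclareMathOperator{\DF}{DF}
\DeclareMathOperator{\Ent}{Ent}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\pr}{\mathbb P}
\newcommand{\mfk}{\mathfrak k}
\newcommand{\mft}{\mathfrak t}
\newcommand{\D}{\mathcal D}
\newcommand{\U}{\mathcal U}
\newcommand{\So}{\mathring S}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}

\title[Extremal metrics on blowups with many centres]{Extremal K\"ahler metrics on blowups: general centres and arbitrary manifolds}
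\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Blow up an extremal K\"ahler manifold along finitely many disjoint submanifolds. If the centre degenerates to a smooth balanced one, we prove that a class with small exceptional divisors contains an extremal metric exactly when it is relatively K-stable, and that it suffices to test degenerations induced by automorphisms of the base. This extends the one-point theorem of Dervan and Sektnan. An example in the plane shows that the last assertion can fail when points collide. We then remove every assumption on the base and prove the point-blowup conjecture attributed to Donaldson: the blowup of a compact K\"ahler manifold at any sufficiently dense finite set admits a metric of constant scalar curvature.
\end{abstract}

\maketitle

\section{Introduction}

Extremal metrics, which include constant scalar curvature K\"ahler (cscK) metrics, are Calabi's candidates for the best metric in a K\"ahler class. Their existence is governed by stability. A uniform version of the Yau--Tian--Donaldson conjecture has recently been proved \cite{DZ,Tru}, and the original version disproved \cite{Liu}. These results do not say which manifolds are stable. Blowups are one of the few settings in which that can be decided.

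Arezzo--Pacard \cite{AP1,AP2}, Arezzo--Pacard--Singer \cite{APS} and Sz\'ekelyhidi \cite{Sz1} gave sufficient conditions for the blowup of an extremal manifold at finitely many points to be extremal. Seyyedali--Sz\'ekelyhidi \cite{SS} treated submanifolds of codimension at least three. Boucksom--Jonsson--Trusiani \cite{BJT} allowed any codimension, provided a maximal torus of automorphisms preserves the centre. A necessary and sufficient condition is known for a single point, by work of Sz\'ekelyhidi \cite{Sz2} completed by Dervan--Sektnan \cite{DS}. The case of several points is raised in \cite[\S3.2]{Sz2}.

All of this work starts from a manifold which is extremal, or close to one. A conjecture attributed to Donaldson, recorded in \cite{Tip,SzICM}, predicts that \emph{any} manifold becomes cscK once enough points are blown up. Sj\"ostr\"om Dyrefelt \cite{SD} recently proved this for projective surfaces. In higher dimensions he obtained cscK metrics by blowing up a submanifold of codimension two. We address both problems.

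We first fix notation. Let $X$ be a compact connected K\"ahler manifold of dimension $n\geq2$, and let $\alpha$ be a class containing an extremal metric $\omega$, with extremal vector field $\xi$. A \emph{centre} is a disjoint union $Z=Z_1\sqcup\dots\sqcup Z_N$ of connected closed complex submanifolds of codimensions $k_i\geq2$. For $\epsilon_i>0$ put
$$\pi:Y=\Bl_ZX\to X,\qquad \alpha_\epsilon=\pi^*\alpha-\sum\epsilon_i[E_i],\qquad w_i=n(k_i-1)\binom{n-1}{k_i-1}\epsilon_i^{k_i-1},$$
and $|w|=\sum w_i$. Let $T$ be a maximal compact torus of the stabiliser of $Z$ in the reduced automorphism group $\Aut_r(X)$. It is then maximal in $\Aut_r(Y)$. By \cite{Cal} we may take $\omega$ to be $T$-invariant. Let $K$ be the connected centraliser of $T$ in the Hamiltonian isometry group, and let $G=K^\C$.

An element $u\in\mfk$ is \emph{rational} if it generates a circle or is zero. Its Hamiltonian $h_u$ is normalised by $\mathcal L_{iu}\omega=dd^ch_u$ and $\int h_u\omega^n=0$. We give $\mfk$ the inner product $\int h_uh_v\omega^n$, and define $\mu_w(Z)\in\mft^\perp$ by
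$$\langle\mu_w(Z),u\rangle=\sum w_i\int_{Z_i}h_u\,\omega^{n-k_i}\qquad(u\in\mft^\perp).$$
Fix $\bar w$ with positive entries and $|\bar w|=1$. Call $Z$ \emph{balanced} if $\mu_{\bar w}(Z)=0$. Call it \emph{smoothly semistable} if $e^{itu}gZ$ converges smoothly to a balanced centre as $t\to\infty$, for some $g\in G$ and some rational $u\in\mfk$. If $u$ is tangent to a $T$-invariant centre $Z'$, write $\Fut_\epsilon(Z',u)$ for its Futaki invariant on $(\Bl_{Z'}X,\alpha_\epsilon)$ relative to $T$.

\begin{theorem}\label{main}
Suppose that $\xi\in\mft$ and that $Z$ is smoothly semistable. There is an $\epsilon_0>0$ such that, whenever $|\epsilon|<\epsilon_0$ and $\big|w/|w|-\bar w\big|<\epsilon_0$, the following are equivalent:
\begin{enumerate}
\item $(\Bl_ZX,\alpha_\epsilon)$ admits an extremal metric;
\item $(\Bl_ZX,\alpha_\epsilon)$ is relatively K-stable;
\item $\Fut_\epsilon(Z',u)>0$ whenever $g\in G$, $u\in\mfk\setminus\mft$ is rational, and $Z'=\lim_{t\to\infty}e^{itu}gZ$ is a centre on whose blowup $\alpha_\epsilon$ is K\"ahler.
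\end{enumerate}
All three hold if $Z$ is balanced. The equivalence also holds without semistability if the orbit $G.Z$ is relatively compact in the space of centres.
\end{theorem}

The last sentence covers a single point, and so recovers the equivalence of \cite[Theorem 1.1]{DS}. In that case $\xi\in\mft$ is necessary for existence \cite[Proposition 40]{Sz2}. The assertion about balanced centres extends \cite{SS} to codimension two and to components of different dimensions, without the invariance assumed in \cite{BJT}. For finite sets, (iii) is made explicit in Proposition \ref{explicit}.

A semistable configuration of points always degenerates to a balanced one in $X^N$, by the slice theorem \cite{HL}. Our hypothesis asks only that no two points collide in this limit. Unstable configurations are obstructed, in the projective setting, by \cite{Sto,DV}. One would like to allow collisions as well, but the resulting statement is false.

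\begin{theorem}\label{counter}
Let $P'\subset\pr^2$ be the sixteen base points of a general pencil of quartics. Let $P''$ consist of twelve points on a line disjoint from $P'$. Polarise the blowup at these points by
$$H-3\epsilon\sum_{p\in P'}E_p-8\epsilon\sum_{p\in P''}E_p.$$
For all small rational $\epsilon>0$, every test configuration induced by a nontrivial one-parameter subgroup of $\Aut(\pr^2)$ has positive Donaldson--Futaki invariant, even if its central fibre is singular. Nevertheless the blowup is K-unstable. Thus {\rm(iii)} holds, while {\rm(i)} and {\rm(ii)} fail.
\end{theorem}

Our last result assumes nothing about $X$. A subset is \emph{$\ell$-dense} if every point of $X$ lies within distance $\ell$ of it. An \emph{$\ell$-net} is a $2\ell$-dense set whose points are at least $\ell$ apart.

\begin{theorem}\label{dense}
Let $(X,\omega)$ be any compact K\"ahler manifold of dimension $n\geq2$, and let $c<\min S(\omega)$. There is an $\ell_0>0$ such that the following hold for $0<\ell<\ell_0$.
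\begin{enumerate}
\item For every $\ell$-net $P$, the blowup $\Bl_PX$ has a K\"ahler metric of constant scalar curvature $c$ in a class $\pi^*[\omega]-\sum\epsilon_p[E_p]$, with all $\epsilon_p$ comparable to $\ell^{2n/(n-1)}$. As $\ell\to0$, these metrics converge to $(X,\omega)$ in the Gromov--Hausdorff sense.
\item For every finite $\ell$-dense set $P$, the blowup $\Bl_PX$ has a cscK metric. If $[\omega]$ is rational, its class can be taken to be rational.
\end{enumerate}
\end{theorem}

This proves the point-blowup conjecture in all dimensions, with no projectivity assumption. Taking $c=0$, every K\"ahler manifold of positive scalar curvature and dimension at least two has a scalar-flat blowup. For surfaces, this is due to Kim--LeBrun--Pontecorvo \cite{KLP}.

Some questions are left open. When the balanced limit is singular, we do not decide whether (i) and (ii) of Theorem \ref{main} are equivalent. We do not extend the criterion of \cite[Theorem 1.2]{DS} for deformations of extremal manifolds. Finally, the $\epsilon_p$ in Theorem \ref{dense} are produced by the proof, and need not be equal.

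\section{The main argument}

\subsection{Preliminaries}
We use $dd^c=\frac i{2\pi}\partial\bar\partial$, $\Ric\nu=-dd^c\log\nu$ for a volume form $\nu$, $S(\eta)=\Lambda_\eta\Ric\eta^n$ and $\Delta=\Lambda_\eta dd^c$. The notation $a\asymp b$ means $C^{-1}a\leq b\leq Ca$.

Let $\eta$ be a $T$-invariant K\"ahler metric on a compact manifold, with moment map $m$. For an invariant potential $\phi$, the metric $\eta_\phi=\eta+dd^c\phi$ has moment map $m_\phi$, where $\langle m_\phi,u\rangle=\langle m,u\rangle+\mathcal L_{iu}\phi$. There is a unique affine function $\lambda$, independent of $\phi$, such that
$$\So(\eta_\phi)=S(\eta_\phi)-\lambda(m_\phi)$$
is $L^2$-orthogonal to all affine functions of $m_\phi$. The relative Futaki invariant of a Killing field commuting with $T$, with Hamiltonian $h$, is $-\int h\So(\eta)\eta^n$.

Define functionals $M,I,I_\lambda,I^\gamma$, vanishing at $0$, whose differentials are the measures
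$$-\So(\eta_\phi)\eta_\phi^n,\qquad\eta_\phi^n,\qquad\lambda(m_\phi)\eta_\phi^n,\qquad n\gamma\wedge\eta_\phi^{n-1}.$$
Here $\gamma$ is a closed $(1,1)$-form, and $I^\gamma$ is monotone if $\gamma\geq0$. With $\Ent(\mu|\nu)=\int\log(\mu/\nu)\mu$, the Chen--Tian formula for the relative Mabuchi energy $M$ reads
\begin{equation}\label{CT}
M(\phi)=\Ent(\eta_\phi^n|\nu)-\Ent(\eta^n|\nu)-I^{\Ric\nu}(\phi)+I_\lambda(\phi).
\end{equation}
It extends $M$ to the space $\mathcal E$ of $T$-invariant potentials of finite energy, which carries Darvas's metric $d_1$. We call $\phi$ \emph{normalised} if $I(\phi)=0$. We use the following known facts.

\begin{enumerate}[label=(P\arabic*),leftmargin=1.1cm]
\item \cite{Dar}, \cite[\S1.2]{BJT}. If $\phi\leq\psi$, then $d_1(\phi,\psi)=I(\psi)-I(\phi)\leq\int(\psi-\phi)\eta_\phi^n$. Also $\int|\phi|\eta^n\leq C_nd_1(\phi,0)$. On a $d_1$-ball about $0$, the functionals $I_\lambda$, $I^\gamma$ for $0\leq\gamma\leq2\eta$, and $\phi\mapsto\int v\,\eta_\phi^n$ for $v$ in the ball, are H\"older continuous. The constants depend only on $n$, the radius and $\sup|\lambda(m)|$.
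\item \cite{BB,BDL,He}. The functional $M$ is convex along geodesics in $\mathcal E$. Every element of $\mathcal E$ is a $d_1$-limit of smooth invariant K\"ahler potentials along which $M$ converges. If $\psi,\phi$ are smooth, and $\dot\phi$ is the initial velocity of the geodesic from $\psi$ to $\phi$, then
$$M(\phi)-M(\psi)\geq-\int\dot\phi\,\So(\eta_\psi)\eta_\psi^n,\qquad\int\dot\phi\,\eta_\psi^n=I(\phi)-I(\psi).$$
\item \cite{CC,He}, in the form recalled in \cite[Introduction]{BJT}. Suppose that $T$ is maximal and that $M$ grows at least linearly, on normalised potentials, in the $d_1$-distance to a $T^\C$-orbit. Then the class contains an extremal metric.
\item On $(X,\omega)$ with $\xi\in\mft$, the normalised minimisers of $M$ on $\mathcal E$ are the normalised potentials $\kappa_g$ of $g^*\omega$, for $g\in G$. Indeed, minimisers are smooth and extremal \cite[\S3]{He}. By \cite{BB,Cal} they are therefore pullbacks of $\omega$ by maps $e^{iu}$, with $u$ a Hamiltonian Killing field. Invariance under $T$ forces $u\in\mfk$.
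\end{enumerate}

Relative K-stability is meant in the sense of \cite{Der}. The relative Donaldson--Futaki invariant of each $T$-equivariant test configuration must be nonnegative, and positive if the component orthogonal to $T$ has nonzero norm. Extremal manifolds have this property \cite{StSz,Der}. The data in Theorem \ref{main}(iii) define a test configuration with central fibre $\Bl_{Z'}X$ and invariant $\Fut_\epsilon(Z',u)$. Hence (i)$\Rightarrow$(ii)$\Rightarrow$(iii), and it remains to prove (iii)$\Rightarrow$(i).

\subsection{Blowups of extremal manifolds}
As in \cite{DS}, we consider the whole family of blowups $\Bl_{gZ}X$. We do not solve an equation on its members. Instead we pull back a reference metric from each of them to $Y$, and study $M$ on a tube around the resulting potentials. There are three steps.

\emph{Step 1} constructs metrics satisfying the one-sided bound $\So\geq-C|w|$. By convexity, this bounds $M$ from below with error $o(|w|)$. The scalar curvature of blowups is estimated for other purposes in \cite{Bro,MY,SW}, and positive scalar curvature is studied variationally in \cite{Sha}.

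\emph{Step 2} shows that $M$ stays above its infimum on the boundary of the tube. It combines Step 1 with a compactness argument modelled on \cite{BJT}.

\emph{Step 3} shows that (iii) makes $M$ proper inside the tube. It uses the moment map geometry of the family, in the spirit of \cite{DH,DS}. Convexity then gives coercivity.

\subsection{Blowups of arbitrary manifolds}
Theorem \ref{dense} is proved by gluing. A small blowup removes scalar curvature of total mass $w_p$ near $p$, so a net of them can cancel the positive function $S(\omega)-c$. Following \cite{AP2}, we treat the $w_p$ as unknowns. Since there is one unknown in each cell of the net, the linearised equation can be solved locally, at a scale where $X$ is almost flat. No global operator on $X$ has to be inverted, and this is why the stability of $X$ plays no role. The proof uses only Sections \ref{model} and \ref{general}.

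\section{The main estimates}

\subsection{The local model}\label{model}
We use Calabi's momentum construction \cite{HS}. Fix $k\geq2$, $0<\epsilon\leq1$ and $\vartheta\in\{0,1\}$. For $\tau\geq\epsilon$ put
$$Q(\tau)=\epsilon^k+(k-1)\epsilon^{k-1}(\tau-\epsilon)+\vartheta\epsilon^{k-1}\int_\epsilon^\tau(\tau-x)x^{-3/4}dx.$$
The function $\tau^k-Q$ is convex. At $\tau=\epsilon$ it vanishes and has derivative $\epsilon^{k-1}$. We may therefore define $\tau(\rho)$ and $f(\rho)$, for $\rho>0$, by
\begin{equation}\label{tau}
\log\frac\tau\rho=\int_\tau^\infty\frac{Q(x)\,dx}{x(x^k-Q(x))},\qquad\rho f'(\rho)=\tau-\rho,\qquad f(1)=0.
\end{equation}
Then $\rho\,d\tau/d\rho=\tau-\tau^{1-k}Q$, and $f-\epsilon\log\rho$ is smooth up to $\rho=0$. The form $\eta_\epsilon=dd^c(|y|^2+f(|y|^2))$ extends to a K\"ahler metric on $\Bl_0\C^k$ in the class $-\epsilon[E]$, with
$$S(\eta_\epsilon)=\tau^{1-k}Q''=\vartheta\epsilon^{k-1}\tau^{1/4-k}.$$
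After dilating by $\sqrt\epsilon$, the metric $\epsilon^{-1}\eta_\epsilon$ depends only on $\vartheta\epsilon^{1/4}\in[0,1]$, and does so smoothly. For bounded $\rho$, \eqref{tau} gives $\tau\asymp\rho+\epsilon$ and
\begin{equation}\label{decay}
|(\rho\partial_\rho)^j(\tau-\rho)|\leq C_j\epsilon^{k-1}\rho^{2-k}\qquad(\rho\geq\epsilon).
\end{equation}
When $\vartheta=0$ this is the Burns--Simanca metric. In that case
\begin{equation}\label{green}
f=\epsilon^{k-1}\Gamma+O(\epsilon^k),\qquad\Gamma(\rho)=\int_1^\rho x^{1-k}dx,
\end{equation}
with all derivatives on compact subsets of $\{\rho>0\}$.

Write $(z,y)\in\C^{n-k}\times\C^k$, $\omega_0=dd^c(|z|^2+|y|^2)$ and $r^2=\epsilon+|y|^2$.

\begin{lemma}\label{transplant}
Let $\omega$ be a K\"ahler form on a fixed ball about the origin, equal to $\omega_0$ at the origin. Let $F$ be a smooth function on the blowup of this ball along $\{y=0\}$, vanishing over the origin. Suppose that $\omega-\omega_0$ and $F$ have $C^6$-norm at most $\ell$, where $\ell$ is bounded. Put $\omega'=\omega+dd^cf(|y|^2e^F)$.

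Consider points of the concentric ball of half the radius at which $|z|\leq r$ and $\ell r$ is small. There $\omega'$ is K\"ahler, has relative distance $O(\ell r)$ from $dd^c|z|^2+\eta_\epsilon$, and satisfies
$$|S(\omega')-S(\omega)-S(\eta_\epsilon)|\leq C\ell\epsilon^{k-1}r^{1-2k}.$$
The same bound holds for $r$ times the gradient of this difference.
\end{lemma}

\begin{proof}
Dilate the coordinates by $r^{-1}$ and the metrics by $r^{-2}$. Near the given point, $A=\omega-\omega_0$ and $F$ are then $O(\ell r)$, with their derivatives. Put $b=(\epsilon/r^2)^{k-1}$. We must show that the rescaled error is $O(\ell rb)$.

If $|y|^2\leq\epsilon$, then $b\asymp1$. The form $\omega'$ is an $O(\ell r)$ perturbation of a product metric from a compact family, and the rescaled $S(\omega)$ is $O(\ell r)$. This gives the claim.

If $|y|^2\geq\epsilon$, then \eqref{decay} gives $\omega'=\omega_0+A+B+O(\ell rb)$, where $B=dd^cf(|y|^2)=O(b)$ and $\omega_0+B$ is uniformly positive. The expression
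$$S(\omega_0+A+B)-S(\omega_0+A)-S(\omega_0+B)$$
is smooth in the $2$-jets of $A$ and $B$, and vanishes when either does. It is therefore $O(\ell rb)$, as is its gradient.
\end{proof}

\subsection{An approximate solution with a one-sided bound}
Until the end of Section \ref{obstruction}, $\omega$ is extremal and $\xi\in\mft$. Let $\D$ be the space of $T$-invariant centres, a locally closed subspace of a product of Douady spaces. The group $G$ acts on $\D$, and the blowups form a smooth family over it.

Choose $K$-invariant Hermitian metrics on the line bundles of the exceptional divisors of this family. Let $\rho_i\leq1$ be the squared norm of the section defining $E_i$. We arrange that the $\rho_i$ equal $1$ outside disjoint neighbourhoods of the $E_i$, and that along $E_i$ the metric is the one induced by $\omega$ on the normal bundle. The form $\theta_i=dd^c\log\rho_i$ extends smoothly across $E_i$, represents $-[E_i]$, and satisfies $\theta_i+C\pi^*\omega>0$.

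We omit $\pi^*$ from now on, and set
$$\omega_\epsilon=\omega+\sum\epsilon_i\theta_i,\qquad\varrho=\prod\rho_i^{k_i-1},\qquad\nu=\omega^n/\varrho.$$
For small $\epsilon$ the form $\omega_\epsilon$ is K\"ahler, and $\nu$ is a smooth volume form on the blowup. Moreover
\begin{equation}\label{onesided}
\omega_\epsilon\geq(1-C|\epsilon|)\omega,\qquad\Ric\nu=\Ric\omega^n+\sum(k_i-1)\theta_i\geq-C\omega.
\end{equation}
All constants are uniform on compact subsets of $\D$. We write $\lambda$ and $\lambda_\epsilon$ for the affine functions of $X$ and of the blowup, so that $S(\omega)=\lambda(m)$.

Let $f_i$ be the model function with parameters $k_i$, $\epsilon_i$ and $\vartheta=1$. Put $f=\sum f_i(\rho_i)$ and $\omega'=\omega+dd^cf$, with moment map $m'$.

\begin{proposition}\label{super}
As $\epsilon\to0$, uniformly on compact subsets of $\D$:
\begin{enumerate}
\item $\omega'=\omega_\epsilon+dd^c\psi$ is K\"ahler, with $\sup|\psi|\to0$;
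\item $\lambda_\epsilon=\lambda+O(|w|)$ and $\So(\omega')\geq-C|w|$;
\item $-\int h_u\So(\omega')\omega'^n=\langle\mu_w(Z),u\rangle+o(|w|)$ for each $u\in\mft^\perp$.
\end{enumerate}
\end{proposition}

\begin{proof}
Near $Z_i$, apply Lemma \ref{transplant} in adapted coordinates centred at the nearest point of $Z_i$. Away from $Z$, the function $f$ is $O(|w|)$ with all derivatives. Thus $\omega'$ is K\"ahler. Since $\rho\partial_\rho(f_i-\epsilon_i\log\rho)=O(\min(\rho,\epsilon_i))$, we obtain (i).

Let $e=S(\omega')-\lambda(m')$. Near $Z_i$ we have $m'-m=O(w_ir^{4-2k_i})$. The lemma therefore gives
$$w_i\big(C^{-1}r^{1/2-2k_i}-Cr^{1-2k_i}\big)\leq e\leq Cw_ir^{1/2-2k_i}.$$
Away from $Z$ we have $e=O(|w|)$. It follows that $e\geq-C|w|$ and $\int|e|\omega'^n\leq C|w|$. The function $(\lambda_\epsilon-\lambda)(m')$ is the $L^2$-projection of $e$ to the affine functions of $m'$, and the Gram matrix of these functions converges to that on $X$. This proves (ii).

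For (iii), write $h=h_u$. By the Poincar\'e--Lelong formula,
$$\Ric\omega'^n=\Ric\omega^n-dd^c\log(\omega'^n/\omega^n)-\sum(k_i-1)[E_i].$$
Hence $\int he\,\omega'^n=J(f)-n\sum(k_i-1)\int_{E_i}h\,\omega'^{n-1}$, where
$$J(f)=\int_{X\setminus Z}\Big(nh\Ric\omega^n\wedge\omega'^{n-1}-n\log\frac{\omega'^n}{\omega^n}\,dd^ch\wedge\omega'^{n-1}-h\lambda(m')\omega'^n\Big).$$
The forms $\omega'$ and $\omega_\epsilon$ have the same restriction to $E_i$. The sum over the $E_i$ therefore contributes $-\langle\mu_w(Z),u\rangle+O(\sum\epsilon_i^{k_i})$.

For a smooth invariant potential $\phi$ on $X$, we have $J(\phi)=\int h\So(\omega_\phi)\omega_\phi^n$. The linearisation of $\So$ at $\omega$ is minus the Lichnerowicz operator, which is self-adjoint and annihilates $h$. So $J$ vanishes to first order at $0$. Its linear part involves only two derivatives, and hence vanishes on all invariant functions in $W^{2,1}(X)$, including $f$.

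The region $\rho_i\leq\epsilon_i$ contributes $O(\epsilon_i^{k_i})$ both to $J(f)$ and to its linear part. On $\rho_i\geq\epsilon_i$, the remaining integrand is $O((\epsilon_i/\rho_i)^{2k_i-2})$, whose integral is $O(\epsilon_i^{k_i}|\log\epsilon_i|)$. Thus $J(f)=o(|w|)$. Finally, $\int h(\lambda_\epsilon-\lambda)(m')\omega'^n=o(|w|)$ by (ii), because $h$ is orthogonal on $X$ to the affine functions of $m$.
\end{proof}

\subsection{Potentials of small Mabuchi energy}
Let $Z^j\to Z^\infty$ in $\D$, and let $\epsilon^j\to0$. Let $\phi_j$ be smooth, invariant, normalised K\"ahler potentials for $\omega_j=\omega_{\epsilon^j}$ on $Y_j=\Bl_{Z^j}X$. A subscript $j$ indicates a functional on $Y_j$.

We write $\phi_j\to\kappa_g$ if $\limsup_j\sup(\phi_j-\kappa_g)\leq0$. By \eqref{onesided}, any smooth K\"ahler potential on $X$ is $\omega_j$-psh for large $j$. Since $I_j(\kappa_g)\to0$, (P1) shows that $\phi_j\to\kappa_g$ implies $d_1(\phi_j,\kappa_g)\to0$.

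\begin{proposition}\label{compact}
Suppose that $d_1(\phi_j,0)\leq2$. Then $M_j(\phi_j)\geq-C$, with $C$ uniform for centres in a compact set and small $\epsilon$. If also $\limsup M_j(\phi_j)\leq0$, then a subsequence satisfies $\phi_j\to\kappa_g$ for some $g\in G$.
\end{proposition}

\begin{proof}
We identify the $Y_j$ smoothly with $Y_\infty$, and apply local results on psh functions in holomorphic product charts of the family. Put $\mu_j=(\omega_j+dd^c\phi_j)^n$.

Since $\omega_j^n\leq C\nu$, compactness of quasi-psh functions and (P1) bound $\sup\phi_j$. Write $\Ric\nu=\gamma-C\omega$ with $\gamma\geq0$. Monotonicity bounds $I_j^\gamma(\phi_j)$ from above, while (P1) bounds $I_j^\omega(\phi_j)$ and $I_{\lambda_{\epsilon^j}}(\phi_j)$. Thus \eqref{CT} gives
$$M_j(\phi_j)\geq\Ent(\mu_j|\nu)-C.$$
This proves the first assertion, and bounds the entropy in the second.

Pass to an $L^1$-limit $\phi$. It descends to an invariant $\omega$-psh function on $X$. Let $v>\phi$ run through a sequence of smooth invariant K\"ahler potentials decreasing to $\phi$. By Hartogs' lemma, $\phi_j\leq v$ for large $j$. Therefore
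\begin{equation}\label{dv}
d_1(\phi_j,v)=I_j(v)\to I(v),
\end{equation}
and so $I(\phi)\geq0$. In particular $\phi$ has finite energy, and hence zero Lelong numbers. Since $1/\varrho\in L^p(X)$ for some $p>1$, the function $e^{-A\phi}$ is $\nu$-integrable for every $A>0$. By Demailly--Koll\'ar \cite{DK}, $e^{-A\phi_j}\to e^{-A\phi}$ in $L^1(\nu)$.

Write $V_j$ for the volume. By (P1) and Jensen's inequality,
$$A\,I_j(v)\leq A\int(v-\phi_j)\mu_j\leq\Ent(\mu_j|\nu)+V_j\log\Big(V_j^{-1}\int e^{A(v-\phi_j)}\nu\Big).$$
Letting $j\to\infty$ and then $v\downarrow\phi$ gives $A\,I(\phi)\leq C$ for every $A$. So $I(\phi)=0$, and the limit in \eqref{dv} tends to zero as $v\downarrow\phi$.

By (P1), the images of the $\mu_j$ on $X$ converge weakly to $\mu=\omega_\phi^n$. The entropy bound prevents a limit on $Y_\infty$ from charging the exceptional divisors, so $\mu_j\to\mu$ there too. It also makes $\log\varrho$ integrable against $\mu$. By lower semicontinuity of entropy,
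$$\liminf\big(\Ent(\mu_j|\nu)-\Ent(\omega_j^n|\nu)\big)\geq\Ent(\mu|\omega^n)+\int\log\varrho\,(\mu-\omega^n).$$
In the energy terms we replace $\phi_j$ by $v$. For $I^\gamma$ we use monotonicity, and for the other terms we use (P1) and \eqref{dv}. In the limit $j\to\infty$, integration by parts gives
$$I^{\Ric\nu}(v)=I^{\Ric\omega^n}(v)+\int\log\varrho\,(\omega_v^n-\omega^n).$$
Altogether,
$$\liminf M_j(\phi_j)\geq\Ent(\mu|\omega^n)-I^{\Ric\omega^n}(v)+I_\lambda(v)+\int\log\varrho\,(\mu-\omega_v^n)-o(1)$$
as $v\downarrow\phi$. Since $\log\varrho$ is upper semicontinuous and $\omega_v^n\to\mu$, the last integral has nonnegative lower limit. Thus $M(\phi)\leq0$ on $X$. By (P4), $\phi=\kappa_g$ for some $g$, and Hartogs' lemma concludes the proof.
\end{proof}

\begin{proposition}\label{first}
Suppose that $\phi_j\to\kappa_{e^{iu}}$ with $u\in\mft^\perp$. Let $\psi_j$ be the normalised potential of the metric $\omega'$ on $Y_j$. Then
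$$M_j(\phi_j)-M_j(\psi_j)\geq\langle\mu_{w^j}(Z^j),u\rangle-o(|w^j|).$$
\end{proposition}

\begin{proof}
Let $\phi_{j,t}$ be the geodesic from $\psi_j$ to $\phi_j$. It is convex in $t$, so $\phi_{j,t}\leq t\kappa_{e^{iu}}+o(1)$. Any limit of these geodesics descends to a subgeodesic on $X$ satisfying the same bound. It therefore lies below the geodesic $\kappa_{e^{itu}}$.

By Hartogs' lemma, $\phi_{j,t}\leq\kappa_{e^{itu}}+o(1)$ for each fixed $t\in(0,1)$. The initial velocity thus satisfies
$$\dot\phi_j\leq(\phi_{j,t}-\psi_j)/t\leq h_u+Ct+o(1).$$
Hence there are constants $\delta_j\to0$ with $q_j=h_u+\delta_j-\dot\phi_j\geq0$. By (P2), $\int\dot\phi_j\,\omega'^n=0$, so $\int q_j\omega'^n\to0$. As $\So(\omega')$ has integral zero, (P2) gives
$$M_j(\phi_j)-M_j(\psi_j)\geq-\int h_u\So(\omega')\omega'^n+\int q_j\So(\omega')\omega'^n.$$
The last term is at least $-C|w^j|\int q_j\omega'^n$, by Proposition \ref{super}(ii). Now apply Proposition \ref{super}(iii).
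\end{proof}

\section{The existence of extremal metrics on blowups}

\subsection{Moment map geometry}
Let $\mathcal S=KT^\C\backslash G$. This is a symmetric space of nonpositive curvature, whose geodesics are the curves $e^{itu}g$ with $u\in\mft^\perp$. We identify subsets of $\mathcal S$ with their preimages in $G$, and write $\mu=\mu_{\bar w}$.

The Kempf--Ness function $\Psi$ on $\mathcal S$ has gradient $\mu(gZ)$ at $g$. Its second derivative in the direction $u$ is a fixed positive multiple of
$$\|u\|^2_{gZ}=\sum\bar w_i\int_{gZ_i}|u^\perp|^2\omega^{n-k_i},$$
where $u^\perp$ is the normal component of the vector field. In particular $\Psi$ is convex.

\begin{lemma}\label{region}
If $Z$ is smoothly semistable, then $\Psi$ has a nonempty sublevel set $\U$ such that $\U.Z$ is relatively compact in $\D$ and $|\mu(gZ)|\geq\delta_0>0$ on $\partial\U$. If $Z$ is balanced, $\U$ can be taken compact in $\mathcal S$.
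\end{lemma}

\begin{proof}
Let $Z^0$ be the balanced limit, $K_0$ its connected stabiliser in $K$, and $G_0=K_0^\C$. As at any zero of a moment map, the stabiliser of $Z^0$ in $\mathfrak g$ is $\mfk_0^\C$.

Embed a neighbourhood of $Z^0$ in $\D$, equivariantly for $K_0$, in its Zariski tangent space. This space consists of the $T$-invariant holomorphic normal fields along $Z^0$, and we give it the weighted $L^2$-norm above. Let $V$ be the orthogonal complement of $\mathfrak g.Z^0$. Let $\mathcal C$ be the intersection of $\D$ with a small closed ball in the nullcone of the $G_0$-representation $V$.

The map $(v,s)\mapsto e^vs$, from $(\mfk_0^\perp)^\C\times(\D\cap V)$ to $\D$, is a $K_0$-equivariant isomorphism near the origin. The field which degenerates a translate of $Z$ to $Z^0$ lies in $\mfk_0$. Projecting its trajectory to $V$, we may therefore move $Z$ within its orbit to a point $s_0\in\mathcal C$.

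For $s\in\mathcal C$, let $\Psi_s$ be the Kempf--Ness function of $s$. We claim that it is bounded below and that, once its infimum is normalised to be zero,
\begin{equation}\label{quadratic}
\Psi_s(e^{iv})\asymp|s|^2+|v|^2\qquad\text{for small }v\in\mfk_0^\perp.
\end{equation}
By the Hilbert--Mumford criterion, there is a $u\in\mfk_0$ such that $s_t=e^{itu}s$ tends to $0$. The norm $|s_t|$ decreases exponentially, and $|\mu(s_t)|\leq C|s_t|$. So $\Psi_s$ converges along this ray, and by convexity the limit is its infimum.

The functions $\Psi_s(e^{itu})$ and $|s_t|^2$ both have second derivative comparable to $|\dot s_t|^2$. Both tend to zero, together with their first derivatives. Integrating twice gives \eqref{quadratic} for $v=0$. Next, $\langle\mu(s),v\rangle=O(|s|^2|v|)$, because $V$ is orthogonal to $\mathfrak g.Z^0$. The second derivative of $\Psi_s$ in the direction $v$ is comparable to $|v|^2$. This proves the claim.

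Use the normal exponential map of the totally geodesic image of $G_0$ to write points of $\mathcal S$ as $e^{iv}h$, with $v\in\mfk_0^\perp$ and $h\in G_0$. For a small $r$, let $\mathcal W$ be the set where $|v|\leq r$ and $|hs_0|\leq r$. The second condition is convex in $h$, so on $\mathcal W$ the linear action agrees with the action on $\D$.

By \eqref{quadratic}, a sufficiently low sublevel set $\U$ meets $\mathcal W$ but not $\partial\mathcal W$. Being connected, it lies in $\mathcal W$, which gives relative compactness. If $\mu$ tended to zero along a sequence in $\partial\U$, a limit would be a balanced point $e^{iv}s$ with $s\in\mathcal C$ and $(v,s)\neq0$. Then $e^{iv}$ would minimise $\Psi_s$, contradicting \eqref{quadratic}.

If $Z=Z^0$, then $T$ is both central and maximal in $K_0$. So $K_0=T$, and $\mathcal W$ is compact.
\end{proof}

If $G.Z$ is relatively compact, we take $\U=\mathcal S$ instead. In either case $\U$ is closed and convex.

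An element $g\in G$ identifies $Y$ with $\Bl_{gZ}X$. Let $\phi_g$ be the normalised potential on $Y$ of the pullback of the metric $\omega_\epsilon$ on $\Bl_{gZ}X$. The function $g\mapsto M(\phi_g)$ descends to $\mathcal S$.

\begin{proposition}\label{convex}
For small $\epsilon$, the function $M(\phi_g)$ differs on $\U$ by a bounded amount from a convex function $\Psi_\epsilon$.
\end{proposition}

\begin{proof}
Complexify a geodesic to $g_\zeta=e^{i\zeta u}g$, with $\zeta$ in a strip $\mathbb S\subset\C$. Let $\Omega_X$ and $\mathcal R_X$ be the pullbacks of $\omega$ and $\Ric\omega^n$ by $(y,\zeta)\mapsto g_\zeta\pi(y)$. Let $\Theta_i$ be the smooth extension of $dd^c\log\rho_i$ on $Y\times\mathbb S$, where $\rho_i$ is pulled back from the family. Put $\Omega=\Omega_X+\sum\epsilon_i\Theta_i$.

The standard second variation of the energy terms in \eqref{CT} is the fibre integral
$$dd^c\big(M(\phi_g)-\Ent(\omega_\epsilon^n|\nu)\big)=\int_Y\Big(\frac{\tilde\Omega^{n+2}}{(n+1)(n+2)}-\Big(\mathcal R_X+\sum(k_i-1)\Theta_i\Big)\wedge\Omega^n\Big).$$
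Here the entropy is computed on $\Bl_{gZ}X$, and we keep the component of degree two on $\mathbb S$. The form $\tilde\Omega=\Omega+\lambda_\epsilon(m)$ is the equivariant extension of $\Omega$, and we split it as $\tilde\Omega_X+\sum\epsilon_i\tilde\Theta_i$.

Monomials containing no $\Theta_i$ or $\tilde\Theta_i$ are pulled back from $X$, and vanish for reasons of degree. In each other monomial we apply the Poincar\'e--Lelong formula to one such factor:
$$\int_Y\tilde\Theta_i\wedge A=dd^c\int_Y\log\rho_i\,A-\int_{E_i}A.$$
This holds for equivariantly closed $A$, because the $T$-action is vertical. The same formula holds without tildes for closed $A$. The entropy and the functions $\int_Y\log\rho_i\,A$ depend continuously on $gZ$ alone, so they are bounded on $\U$.

Subtracting them leaves a function $\Psi_\epsilon$ on $\mathcal S$ such that $dd^c\Psi_\epsilon$ is the sum over $i$ of
$$\int_{E_i}\Big((k_i-1)\Omega^n+\mathcal R_X\wedge\frac{\Omega^n-\Omega_X^n}{\Theta_i}-\frac{\tilde\Omega^{n+2}-\tilde\Omega_X^{n+2}}{(n+1)(n+2)\tilde\Theta_i}\Big).$$
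The quotients are polynomials, since on $E_i$ we have $\Omega=\Omega_X+\epsilon_i\Theta_i$. A monomial needs at least $k_i-1$ factors of $\Theta_i$ to have nonzero integral along the fibres of $E_i\to Z_i$. The leading term is therefore
$$(k_i-1)\binom n{k_i-1}\epsilon_i^{k_i-1}\int_{Z_i}\Omega_X^{n-k_i+1},$$
which is a positive multiple of $w_i\|u^\perp\|^2_{L^2(gZ_i)}$. Every other term carries a factor $\epsilon_i^{k_i}$.

To bound those terms, embed $E_i$ in the bundle over $X$ of pairs $(W,l)$, where $W\subset T_xX$ has codimension $k_i$ and $l$ is a line in $T_xX/W$. Each term is the fibre integral of the pullback of a bounded form on this bundle. It depends quadratically on the normal velocity of the embedded $E_i$, which is controlled by the $1$-jet of $u^\perp$. Since $u^\perp$ is holomorphic, these terms are $O(\epsilon_i^{k_i})\|u^\perp\|^2_{L^2(gZ_i)}$, uniformly on $\U$. So the contribution of each $E_i$ is nonnegative for small $\epsilon$.
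\end{proof}

\subsection{Stability as the only obstruction}\label{obstruction}

\begin{proposition}\label{proper}
If $\epsilon$ is small and {\rm(iii)} of Theorem \ref{main} holds, then $M(\phi_g)\to+\infty$ as $g\to\infty$ in $\U\subset\mathcal S$.
\end{proposition}

\begin{proof}
Otherwise a sublevel set of $\Psi_\epsilon|_\U$ is closed, convex and unbounded. It then contains a ray $e^{itu}g$ with $0\neq u\in\mft^\perp$. The centres $Z^t=e^{itu}gZ$ stay in a compact set, so $\langle\mu(Z^t),u\rangle$ is bounded. Hence $\int_0^\infty\|u\|^2_{Z^t}dt<\infty$, and some limit point $Z'$ is fixed by $u$.

Let $T'$ be the torus generated by $T$ and $u$, and linearise its action on $\D$ near $Z'$. The flow becomes $\dot s=As$ with $A$ Hermitian, so $\frac d{dt}|s|^2\leq C|\dot s|^2$. The finiteness of the integral now forces $Z^t\to Z'$. For large $t_0$, the point $Z^{t_0}$ therefore lies in the sum of the negative eigenspaces of $A$. Consequently $e^{itu'}Z^{t_0}\to Z'$ for every $u'\in\mft'$ close to $u$.

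By (iii), the linear function $\Fut_\epsilon(Z',\cdot)$ on $\mft'$ is positive at all rational points near $u$. It is therefore positive at $u$. On the other hand, the velocity of $\phi_{e^{itu}g}$ is the Hamiltonian of $u$ on the family of blowups, restricted to $\Bl_{Z^t}X$. So the derivative of $M$ along the ray tends to $\Fut_\epsilon(Z',u)>0$. This is impossible, as $M$ is bounded above on the ray.
\end{proof}

Let $\Sigma=\{\phi_g:g\in\U\}$. Let $\mathcal T$ be the tube of normalised potentials $\phi\in\mathcal E$ with $d_1(\phi,\Sigma)\leq1$.

\begin{proposition}\label{barrier}
If $\epsilon_0$ is small enough, then for each $\epsilon$ as in Theorem \ref{main} there is a $\delta\in(0,1)$ such that $M(\phi)\geq\inf_{\mathcal T}M+\delta$ for all $\phi\in\mathcal T$ with $d_1(\phi,\Sigma)=1$.
\end{proposition}

\begin{proof}
Suppose not. By (P2), there are $\epsilon^j\to0$ with $w^j/|w^j|\to\bar w$, and smooth normalised potentials $\phi_j$, such that
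\begin{equation}\label{contra}
d_1(\phi_j,\Sigma_j)\to1,\qquad M_j(\phi_j)\leq\inf_{\mathcal T_j}M_j+o(|w^j|).
\end{equation}
Choose $g_j\in\U$ with $d_1(\phi_j,\phi_{g_j})\leq2$, and view everything on $\Bl_{g_jZ}X$. We pass to subsequences freely. Proposition \ref{compact} gives $\phi_j\to\kappa_g$ for some $g\in G$. For $a$ in a compact subset of $G$, the potential $\phi_{ag_j}$ becomes $\kappa_a+o(1)$, uniformly. Thus $d_1(\phi_j,\phi_{gg_j})\to0$.

By \eqref{contra}, the distance from $gg_j$ to $\U$ in $\mathcal S$ is bounded away from zero. If $\U=\mathcal S$, this is already a contradiction. Otherwise the distance is also bounded above, and we let $g_j'\in\partial\U$ be the nearest point. For a suitable representative we have $gg_j\in Ke^{iu_j}g_j'$, where $u_j$ is a positive multiple of the gradient $\mu(g_j'Z)$. We may assume that $u_j\to u\neq0$ and that $g_j'Z$ converges.

The elements $g_j'g_j^{-1}$ are bounded in $G$, so on $\Bl_{g_j'Z}X$ we have $\phi_j\to\kappa_{e^{iu}}$. Proposition \ref{first} and Lemma \ref{region} give
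$$M_j(\phi_j)\geq M_j(\psi_j)+|w^j|\big(\delta_0|u|-o(1)\big).$$
Since $\psi_j\in\mathcal T_j$ by Proposition \ref{super}(i), this contradicts \eqref{contra}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Assume (iii), or assume that $Z$ is balanced, so that $\U$ is compact. In both cases $M(\phi_g)$ is proper on $\U$. By Proposition \ref{compact} and (P2), $M\geq M(\phi_g)-C$ on the ball of radius $2$ about $\phi_g$. Hence $M_0=\inf_{\mathcal T}M$ is finite, and the set $\{\phi\in\mathcal T:M(\phi)\leq M_0+1\}$ is bounded modulo $T^\C$.

Choose $\phi_*\in\mathcal T$ with $M(\phi_*)<M_0+\delta/2$. Choose $R$ such that every point of that set is at distance less than $R$ from the orbit $T^\C.\phi_*$.

Let $\phi$ be normalised and at distance $D>R+1$ from this orbit. After translating by $T^\C$, we may assume that $d_1(\phi,\phi_*)\leq D+1$. On the geodesic from $\phi_*$ to $\phi$, the point at arc length $R+1$ is at distance at least $R$ from the orbit. Either this point lies in $\mathcal T$, and then $M>M_0+1$ there, or the geodesic has already met $\{d_1(\cdot,\Sigma)=1\}$. In both cases $M$ has risen by at least $\delta/2$ within arc length $R+1$. Convexity gives
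$$M(\phi)\geq M(\phi_*)+\frac{\delta D}{2(R+1)}.$$
Since $M$ is bounded below on bounded sets, (P3) provides an extremal metric.
\end{proof}

\subsection{The criterion for points}
For finite sets, the invariants in (iii) are sums of the one-point contributions computed in \cite{Sz1,Sz2}. We record them in our normalisation. Let $\hat S_\epsilon$ be the average scalar curvature of $(Y,\alpha_\epsilon)$, and normalise $\xi$ so that $S(\omega)-h_\xi$ is constant.

\begin{proposition}\label{explicit}
Let $Z'=\{q_1,\dots,q_N\}$. Add to $u$ the element of $\mft$ which makes it orthogonal to $\mft$ for the Futaki--Mabuchi product of $(\Bl_{Z'}X,\alpha_\epsilon)$. Then
$$\Fut_\epsilon(Z',u)=-\langle\xi,u\rangle+\sum_i\big(A_ih_u(q_i)+B_i\Delta h_u(q_i)\big),$$
where $A_i=n(n-1)\epsilon_i^{n-1}-\hat S_\epsilon\epsilon_i^n$ and $B_i=(n-2)\epsilon_i^n-\frac1{n+1}\hat S_\epsilon\epsilon_i^{n+1}$.
\end{proposition}

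\begin{proof}
For such $u$, the relative and absolute Futaki invariants agree. The changes in $\int h_u\omega^n$ and $\int h_uS\,\omega^n$ under blowing up are local and independent of the metric, so they can be computed in a toric model. There they are $n!$ times the changes in the integrals of an affine function over a polytope and over its boundary, when a corner simplex of size $\epsilon_i$ is cut off. The first integral decreases by $\epsilon_i^nh_u(q_i)+\epsilon_i^{n+1}\Delta h_u(q_i)/(n+1)$. The second decreases by $n(n-1)\epsilon_i^{n-1}h_u(q_i)+(n-2)\epsilon_i^n\Delta h_u(q_i)$. Substituting into $\int h_u(\hat S_\epsilon-S)\omega^n$ gives the formula.
\end{proof}

\subsection{Colliding points}
Let $\Lambda$ be the line in Theorem \ref{counter}. Put $a_p=3$ on $P'$ and $a_p=8$ on $P''$, and let $Z$ now be the subscheme with ideal $\prod\mathfrak m_p^{a_p}$.

Given a one-parameter subgroup $\gamma$, let $\mathcal Z\subset\pr^2\times\C$ be the closure of the family $\gamma(t)Z$. The \emph{induced test configuration} is $\Bl_{\mathcal Z}(\pr^2\times\C)$, polarised by $H$ minus $\epsilon$ times the exceptional divisor, as in \cite{Sto}. When the limit points are distinct, it is the test configuration in Theorem \ref{main}(iii). The blowup $Y$ has no nonzero holomorphic vector fields, so $T$ is trivial.

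\begin{proof}[Proof of Theorem \ref{counter}]
First let $\gamma$ fix $\Lambda$ pointwise and contract its complement to a point $q$. Blow up $(q,0)\in\pr^2\times\C$, with exceptional plane $D$. The strict transforms of the orbit closures of our points are now disjoint sections. Blow these up as well, with exceptional divisors $\mathcal E_p$, and set
$$\mathcal L_c=H-c\epsilon D-\epsilon\sum a_p\mathcal E_p.$$
The strict transform of $D$ is $\Bl_{P'}\pr^2$. On it, $\mathcal L_c$ is $\epsilon$ times $(c-12)H+3(4H-\sum_{P'}E_p)$. So for fixed $c>12$ and small $\epsilon$, the class $\mathcal L_c$ is relatively ample and defines a test configuration.

Near $(q,0)$, the ideal of $\mathcal Z$ is $(F_1,F_2)^3$, where $F_1,F_2$ are the homogeneous quartics spanning the pencil. This is because powers of a complete intersection ideal have no embedded components. Thus $\mathcal L_{12}$ is pulled back from the induced test configuration. The latter is normal, since over $(q,0)$ it is a hypersurface which is singular only along a curve.

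We compute the invariants as in Ross--Thomas \cite{RT}. Put $s=1-c\epsilon$. The filtration of the sections of the $k$-th power of the polarisation is by $\min(\operatorname{ord}_\Lambda,sk)$. For $c>12$ and $j\leq sk$, the $j$-th piece is $H^0(Y,kP_{j/k})$, where
$$P_x=(1-x)H-3\epsilon\sum_{P'}E_p-(8\epsilon-x)_+\sum_{P''}E_p.$$
Its higher cohomology vanishes for large divisible $k$, by Kodaira vanishing on $Y$ or on $\Bl_{P'}\pr^2$. Put
\begin{align*}
v(x)&=P_x^2=(1-x)^2-144\epsilon^2-12(8\epsilon-x)_+^2,\\
d(x)&=-K_Y\cdot P_x=3(1-x)-48\epsilon-12(8\epsilon-x)_+.
\end{align*}
Summing the Riemann--Roch formula over $1\leq j\leq sk$ gives
$$2\DF(\mathcal L_c)=\frac{d(0)}{v(0)}\int_0^sv-\int_0^sd+\frac{v(0)-v(s)}2=(c^2-48c+480)\epsilon^2+O(\epsilon^3).$$
The intersection formula for $\DF$ is continuous in $c$, so this also holds at $c=12$. For $c=24$ the coefficient is $-96$. Hence $Y$ is K-unstable, and has no cscK or extremal metric \cite{Don}. For the induced test configuration, $c=12$ and the coefficient is $48$.

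It remains to treat all $\gamma$ with one bound on $\epsilon$. Choose a degree $e$ in which all ideals with the Hilbert polynomial of $Z$ are regular. Their pieces of degree $e$ are points of a Grassmannian. The surface $Y$ embeds in the product of $\pr^2$ with the projectivised tautological bundle of this Grassmannian. The induced test configurations are the orbit closures of $[Y]$ under one-parameter subgroups, in the Hilbert scheme of this product.

By the Knudsen--Mumford expansion, it follows that
$$v(0)\DF(\gamma)=\sum_j\epsilon^jW_j(\gamma),$$
where the finitely many $W_j$ are Hilbert--Mumford weights of fixed linearised $\mathbb Q$-line bundles. Conjugate $\gamma$ into the diagonal torus. The tuple $(W_j)$ is then one of finitely many tuples of continuous, positively homogeneous, rational piecewise linear functions on its Lie algebra \cite[Chapter 2]{MFK}.

By \cite[Theorem 1.3]{Sto}, $W_0=0$ and $W_1$ is a positive multiple of the weight of the cycle $a=\sum a_pp$, which has degree $144$. That weight is a nonnegative combination of $48-a(x)$ and $96-a(l)$, where $x\in l$ is the flag of $\gamma$. Every point has mass at most $8$, the line $\Lambda$ has mass $96$, and every other line has mass at most $20$. So $W_1\geq0$, with equality only for the subgroups considered first. For those we found $W_2>0$. By compactness of the unit circle in the Lie algebra, $W_1+\epsilon W_2+\cdots>0$ for all nontrivial $\gamma$ once $\epsilon$ is small.
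\end{proof}

\section{The case of an arbitrary manifold}\label{general}

\subsection{The geometric setup}
Let $(X,\omega)$, $c$ and the $\ell$-net $P$ be as in Theorem \ref{dense}. Constants in this section do not depend on $\ell$ or $P$, and $o(1)$ refers to $\ell\to0$. Distances are normalised so that $|z|$ is the distance to the origin for $\omega_0=dd^c|z|^2$.

Multiply $\omega$ by $100\ell^{-2}$ and divide $c$ by the same number, keeping their names. The points of $P$ are now at least $10$ apart, and $P$ is $20$-dense. Moreover
$$S(\omega)-c=\ell^2\sigma,\qquad\sigma\geq C^{-1},\qquad\|\sigma\|_{C^1}\leq C.$$
About each $p\in P$ we have dilated holomorphic coordinates $z$ with $\omega=\omega_0$ at $p$. On $B_p(R)=\{|z|<R\}$ they satisfy $\|\omega-\omega_0\|_{C^j}\leq C_{R,j}\ell$, for any fixed $R$ and small $\ell$.

We use the model of Section \ref{model} with $k=n$ and $\vartheta=0$. The function $\Gamma=\Gamma(|z|^2)$ satisfies $\Delta_0\Gamma=|z|^{2-2n}$, and so $\Delta_0^2\Gamma=-n(n-1)\delta_0$ with respect to the volume form $\omega_0^n$. Fix a cutoff function $\chi(z)$ equal to $1$ for $|z|\leq1$ and to $0$ for $|z|\geq2$. Then
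\begin{equation}\label{zeta}
\Delta_0^2(\chi\Gamma)=n(n-1)(\zeta-\delta_0),
\end{equation}
where $\zeta$ is smooth, is supported in $\{1\leq|z|\leq2\}$, and has $\int\zeta\omega_0^n=1$. Let $\zeta_p$ be its copy at $p$. We give $\R^P$ the maximum norm.

\begin{lemma}\label{net}
For small $\ell$ there is a uniformly bounded linear map $v\mapsto(\phi,b)$, from $C^{0,1/2}(X)$ to $C^{4,1/2}(X)\times\R^P$, such that
$$\Delta^2\phi+\sum b_p\zeta_p=v.$$
For $v=\sigma$, the resulting pair $(\phi^0,a^0)$ satisfies $a_p^0\asymp1$ for all $p$.
\end{lemma}

\begin{proof}
Choose a partition of unity $\chi_p\geq0$ supported in the $B_p(30)$, with uniformly bounded derivatives and with $\int\chi_p\omega_0^n\geq C^{-1}$. Put
$$b_p=\int\chi_pv\,\omega_0^n,\qquad v_p=\chi_pv-b_p\zeta_p,\qquad u_p=-\frac{\Gamma*v_p}{n(n-1)},$$
where the convolution is taken in the coordinates at $p$. Then $\Delta_0^2u_p=v_p$, and Schauder estimates bound $u_p$ in $C^{4,1/2}$ on each fixed ball. Since $v_p$ has integral zero,
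$$|\nabla^ju_p|\leq C_j\|v\|\,|z|^{3-2n-j}\qquad(|z|\geq60).$$

For $R\geq60$, let $\phi=\sum_p\chi(z/R)u_p$. Cutting off changes $\Delta_0^2u_p$ by $O(R^{-2n-1}\|v\|)$ in $C^1$. When $\ell$ is small in terms of $R$, each point of $X$ lies in at most $CR^{2n}$ of the balls $B_p(2R)$. Therefore
$$\Big\|\Delta^2\phi+\sum b_p\zeta_p-v\Big\|_{C^{0,1/2}}\leq(CR^{-1}+C_R\ell)\|v\|,$$
with $C$ independent of $R$. Fix $R$ large, and then take $\ell$ small. A Neumann series corrects this approximate inverse to an exact one.

The norm of $v\mapsto b$ does not depend on $R$, so the correction changes each $b_p$ by $O(R^{-1}+C_R\ell)\|v\|$. Since $\int\chi_p\sigma\,\omega_0^n\geq C^{-1}$, the last assertion holds once $R$ is large enough.
\end{proof}

\subsection{The approximate solutions}
Let $\mathcal A$ be the cube of those $a\in\R^P$ with $|a-a^0|\leq\frac12\min_pa_p^0$. For $a\in\mathcal A$, define $\epsilon_p$ by
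$$n(n-1)\epsilon_p^{n-1}=\ell^2a_p.$$
Then $\epsilon_p\asymp\epsilon:=\ell^{2/(n-1)}$. Let $f_p$ be the model function with parameter $\epsilon_p$. On $Y=\Bl_PX$ put
$$\omega_a=\omega+\sum_pdd^c\big(\chi(z)f_p(|z|^2)\big).$$
This is a K\"ahler metric in $[\omega]-\sum\epsilon_p[E_p]$, and it depends smoothly on $a$.

Let $r=(\epsilon+|z|^2)^{1/2}$ on $B_p(1)$, and extend it so that $r\asymp1$ elsewhere. The metrics $\omega_a$ have uniformly bounded geometry at scale $r$, and are uniformly equivalent at that scale. We use weighted norms as in \cite{AP1,Sz1}. For a function $v$, let $\|v\|_{j,\beta}$ be the supremum over $y\in Y$ of $r(y)^{-\beta}$ times the $C^{j,1/2}$-norm of $v$ on a ball of fixed small radius about $y$, for the metric $r(y)^{-2}\omega_{a^0}$. For a $(1,1)$-form we first multiply by $r(y)^{-2}$, so that $\|\omega_a\|_{j,0}\asymp1$.

Set $\beta=\frac92-2n$. We measure potentials, taken modulo constants, and functions by
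$$\|\phi\|_*=\|dd^c\phi\|_{2,\beta-2},\qquad\|v\|_{**}=\|v\|_{0,\beta-4}.$$
So $\|v\|_{**}\leq1$ implies $|v|\leq r^{1/2-2n}$. Write
$$S(\omega_a+dd^c\phi)=S(\omega_a)+L_a\phi+N_a(\phi),$$
where $L_a$ is the linearisation. Functions on $X$ are pulled back to $Y$ without comment.

\begin{lemma}\label{three}
The following hold uniformly for $a\in\mathcal A$.
\begin{enumerate}
\item $\|S(\omega_a)-S(\omega)+\ell^2\sum a_p\zeta_p\|_{**}=o(\ell^2)$.
\item If $\|\phi\|_{C^{4,1/2}(X)}\leq1$, then $\|\phi\|_*\leq C$ and $\|L_a\phi+\Delta^2\phi\|_{**}=o(1)$.
\item If $\|\phi\|_*$ and $\|\psi\|_*$ are $O(\ell^2)$, then $\|dd^c\phi\|_{2,0}=O(\epsilon^{1/4})$ and
$$\|N_a(\phi)-N_a(\psi)\|_{**}\leq C\epsilon^{1/4}\|\phi-\psi\|_*.$$
\end{enumerate}
\end{lemma}

\begin{proof}
(i) On $B_p(1)$, Lemma \ref{transplant} with $F=0$ bounds the error by $C\ell^3r^{1-2n}$. On $B_p(2)\setminus B_p(1)$, equations \eqref{green} and \eqref{zeta} give
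$$S(\omega_a)=S(\omega)-\epsilon_p^{n-1}\Delta_0^2(\chi\Gamma)+O(\ell^3+\epsilon^n)=S(\omega)-\ell^2a_p\zeta_p+o(\ell^2).$$
These estimates also hold for one scaled derivative. Elsewhere the error vanishes.

(ii) We have $\|dd^c\phi\|_{2,0}\leq C$ and $\beta<2$, which gives the first bound. The linearisation at $\omega$ is $-\Delta^2\phi+O(\ell)$. Where $|z|^2\geq\epsilon$, \eqref{decay} shows that $L_a\phi$ differs from it by $O(\epsilon^{n-1}r^{-2n})$ in the scaled H\"older norm. Where $|z|^2\leq\epsilon$, the same bound holds because both terms are $O(\epsilon^{-1})$. Multiplying by $r^{2n-1/2}$ gives $O(\ell+\epsilon^{n-5/4})=o(1)$.

(iii) Since $r\geq\sqrt\epsilon$ and $\ell^2=\epsilon^{n-1}$, we have $\ell^2r^{\beta-2}\leq\epsilon^{1/4}$. This gives the first bound. After rescaling by $r$, the term $N_a(\phi)$ is a smooth function of the $2$-jet of $dd^c\phi$ which vanishes to second order at zero. The second bound follows.
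\end{proof}

\subsection{The linearisation}
We need one standard fact about the Burns--Simanca metric $\eta$ on $\Bl_0\C^n$; see \cite[\S5]{AP1} and \cite[Chapter 8]{SzBook}. Its linearised scalar curvature operator
$$L_\eta:C^{4,1/2}_\beta\to C^{0,1/2}_{\beta-4}$$
has a bounded right inverse, for every $n\geq2$. Indeed, $L_\eta$ is minus the Lichnerowicz operator, and it is Fredholm because $\beta$ is not an integer. Its cokernel is its kernel at the dual weight $4-2n-\beta=-\frac12$. That kernel is zero, since a decaying solution gives a holomorphic vector field which vanishes at infinity. By scaling, the bound is the same for all $\eta_{\epsilon_p}$.

\begin{proposition}\label{inverse}
For small $\ell$, the operator $(\phi,b)\mapsto-L_a\phi+\sum b_p\zeta_p$ has a right inverse $\mathcal Q_a$ which is uniformly bounded from $\|\cdot\|_{**}$ to $\|\phi\|_*+|b|$. It can be chosen to depend continuously on $a\in\mathcal A$.
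\end{proposition}

\begin{proof}
Let $\|v\|_{**}\leq1$. For each $p$, regard $\chi v$ as a function on $\Bl_0\C^n$. Solve $-L_{\eta_{\epsilon_p}}u_p=\chi v$ with $\|u_p\|_{4,\beta}\leq C$. The functions $\phi_p=\chi(z/2)u_p$ have disjoint supports in $Y$, and
$$-L_{\eta_{\epsilon_p}}\phi_p=\chi v+v_p,$$
where $v_p$ is supported in $\{2\leq|z|\leq4\}$ and is bounded in $C^{0,1/2}$. On $B_p(4)$ we have $\|\omega_a-\eta_{\epsilon_p}\|_{3,0}=o(1)$. So replacing $L_{\eta_{\epsilon_p}}$ by $L_a$ costs only $o(1)$ in the norm $\|\cdot\|_{**}$.

The remainder $v'=v-\sum_p(\chi v+v_p)$ vanishes on every $B_p(1)$. It is therefore a bounded element of $C^{0,1/2}(X)$. Let $(\phi',b)$ be the solution for $v'$ given by Lemma \ref{net}. By Lemma \ref{three}(ii), the pair $(\phi'+\sum\phi_p,b)$ is uniformly bounded, and is mapped to $v+o(1)$. The construction is linear in $v$, so a Neumann series gives a right inverse.

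For fixed $\ell$, the operator is norm-continuous in $a$. A right inverse at one point of $\mathcal A$ therefore extends to a continuous family nearby, with at most twice its norm. Convex combinations of right inverses are right inverses, so a partition of unity on $\mathcal A$ finishes the proof.
\end{proof}

\subsection{Solving the non-linear equation}

\begin{proof}[Proof of Theorem \ref{dense}]
Recall that $\Delta^2\phi^0+\sum a_p^0\zeta_p=\sigma$. By Lemma \ref{three}(i) and (ii), the function
$$e_a=S(\omega_a)+\ell^2L_a\phi^0-c-\ell^2\sum(a_p^0-a_p)\zeta_p$$
satisfies $\|e_a\|_{**}=o(\ell^2)$, uniformly in $a$. Consider the map
$$(\psi,b)\mapsto\mathcal Q_a\big(e_a+N_a(\ell^2\phi^0+\psi)\big)$$
on the ball $\|\psi\|_*+|b|\leq\ell^2$. By Lemma \ref{three}(iii) and Proposition \ref{inverse}, it has Lipschitz constant $O(\epsilon^{1/4})$ and takes values of norm $o(\ell^2)$. It therefore has a unique fixed point $(\psi(a),b(a))$, which is continuous in $a$ and has norm $o(\ell^2)$.

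The form $\hat\omega_a=\omega_a+dd^c(\ell^2\phi^0+\psi(a))$ is K\"ahler by Lemma \ref{three}(iii). The fixed point equation says that
$$S(\hat\omega_a)=c+\sum_p\big(b_p(a)+\ell^2(a_p^0-a_p)\big)\zeta_p.$$
For small $\ell$, the continuous map $a\mapsto a^0+\ell^{-2}b(a)$ sends the cube $\mathcal A$ into itself. By Brouwer's theorem it has a fixed point, and there $S(\hat\omega_a)=c$. This metric is smooth by elliptic regularity. Undoing the rescaling multiplies each $\epsilon_p$ by $\ell^2/100$, which gives the size claimed in (i).

For the convergence, note that $\hat\omega_a$ is within a factor $1+o(1)$ of $\omega$ outside the sets $B_p(\epsilon^{1/4})$. These sets have diameter $o(1)$ for both metrics, and lie at mutual distance at least $1$. So the blowdown map changes distances by a factor $1+o(1)$ and an additive $o(1)$. This proves (i).

For (ii), let $P$ be finite and $\ell$-dense for the original metric. A maximal subset $P_0$ whose points are at least $\ell$ apart is an $\ell$-net, so $\Bl_{P_0}X$ is cscK by (i). The unit sphere of $H^0(X,TX)$ is compact, so for small $\ell$ no nonzero holomorphic vector field on $X$ vanishes on a $2\ell$-dense set. Hence $\Bl_{P_0}X$ has no nonzero holomorphic vector fields.

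By Arezzo--Pacard \cite[Theorem 1.1]{AP1}, the blowup of such a cscK manifold at any finite set is cscK, in suitable classes with small exceptional divisors. We apply this to $P\setminus P_0$. Finally, on a manifold without holomorphic vector fields the cscK classes form an open set \cite{LS}. The $\epsilon_p$ can therefore be perturbed to rational numbers.
\end{proof}

\end{document}
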